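\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\title{Central configurations of $n$ equal masses in dimension $n-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the central configurations of $n$ equal masses which span an affine space of dimension $n-2$, that is, the Dziobek configurations with equal masses. Their list was known for $n=4$ and, through a computer-assisted proof, for $n=5$. We give it for every $n$: there are exactly $\lfloor (n-2)^2/4\rfloor+2$ of them, and all but two are convex. The first step is a symmetry theorem. The bodies always split into at most three groups, and every permutation preserving the groups is realized by an isometry.
\end{abstract}

\bigskip
\centerline{\bf 1. Introduction}
\medskip

A configuration of point masses is central if the Newtonian accelerations are a common negative multiple of the positions, measured from the center of mass. Central configurations are the shapes of the homothetic motions, and they govern total collisions. Complete lists valid for any number $n$ of bodies are rare. In dimension one there is one central configuration for each ordering of the bodies [Mou]. In dimension $n-1$ there is only the regular simplex. The next case is dimension $n-2$, which includes four bodies in the plane and five bodies in space. The central configurations of this dimension are named after Dziobek [Dzi].

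Here is what was known about them. Moeckel [Moe] proved that their number is finite for generic masses, a statement which does not apply to any prescribed choice of masses. Finiteness for all positive masses holds for $n=4$ [HaM], and was recently announced for $n=5$ [LiL]. For four equal masses, Albouy proved that there is always an axis of symmetry [Alb1], and then that there are three configurations [Alb2]. For five equal masses, symmetry was obtained in the convex case ([FaK], [AFS]), and the symmetric configurations were studied in [KoL]. The general question of symmetry for five equal masses became Problem 13 in the list [ACS]. Moczurad and Zgliczy\'nski settled it by interval arithmetic ([MZ1], [MZ2]), finding in particular four three-dimensional configurations.

For larger $n$, the enumerations we know of assume a symmetry from the start. Leandro [Lea] studied a regular simplex with two further bodies on its axis, and Dias and Tsai [DiT] consider this class in any dimension. To our knowledge, the Dziobek configurations with equal masses had not been classified, or shown to be symmetric, for any $n\geq6$.

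We approach this problem with the idea used by Albouy and Fu [AlF] for four identical satellites. They show that the third derivative of a certain function has a constant sign, and conclude, by comparing chords of its graph, that some of the unknowns must coincide. In our problem the $n$ unknowns are points where one function takes the same value. This function depends on the configuration, but a fixed differential operator of third order gives it a constant sign as soon as the unknowns are small enough. A horizontal line then meets its graph at most three times.

We count configurations up to similarity and renumbering of the bodies. A configuration is {\sl convex} if each body is a vertex of the convex hull.

\medskip
{\bf Theorem.} For each $n\geq4$ there are exactly $\lfloor (n-2)^2/4\rfloor+2$ central configurations of $n$ equal masses of dimension $n-2$. They are:

(i) the regular simplex with $n-1$ vertices, together with its center;

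(ii) one other non-convex configuration, formed by a regular simplex with $n-2$ vertices and two bodies on its axis;

(iii) for each pair $p\geq r\geq2$ with $p+r\leq n$, one convex configuration, formed by regular simplices with $p$, $q=n-p-r$ and $r$ vertices, lying in mutually orthogonal subspaces. If $q=0$ there are two simplices, with the same center. If $q>0$ the three centers are on a line orthogonal to the three simplices.
\medskip

For $n=4,5,6,7,8,\dots$ the numbers are $3,4,6,8,11,\dots$ The case $n=4$ is the result of [Alb1] and [Alb2], and we assume $n\geq5$ from now on. The proof needs no computer; its numerical content is a few evaluations of square and cube roots.

The hypotheses deserve a comment. The symmetry is a feature of the dimension $n-2$, since there are planar central configurations of eight equal masses with no axis of symmetry [MZ1]. The constants in our inequalities are tied to Newton's exponent, and we claim nothing for other laws of force.

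\bigskip
\centerline{\bf 2. Study of a function}
\medskip

We first recall the equations, in the form due to [Dzi] and [Alb1] (see also [Alb3], [Moe]). Let ${\bf x}_i$ be the positions and $s_{ij}=|{\bf x}_i-{\bf x}_j|^2$. After a change of scale, the configuration is central if and only if
$$\sum_{j\neq i}(1-s_{ij}^{-3/2})({\bf x}_j-{\bf x}_i)=0,\qquad i=1,\dots,n.$$
In dimension $n-2$ there is, up to a factor, one $z\neq0$ with $\sum z_i=0$ and $\sum z_i{\bf x}_i=0$. Consider the symmetric matrix with off-diagonal entries $1-s_{ij}^{-3/2}$ and zero row sums. Its rows are multiples of $z$, and it is not zero, because the configuration is not a regular simplex. So we can normalize $z$ in such a way that $1-s_{ij}^{-3/2}=\pm z_iz_j$. The sign is $+$, because $\sum_{i\neq j}z_iz_j(s_{ij}-1)=\sum z_i^2>0$. Thus
$$s_{ij}=\phi(z_iz_j),\qquad \phi(u)=(1-u)^{-2/3}.$$
As $\sum_j z_js_{ij}=\sum_j z_j|{\bf x}_j|^2$ does not depend on $i$, we get
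\begin{equation}\label{sys}
\sum z_i=0,\qquad t_1=\cdots=t_n,\qquad\hbox{where}\quad t_i=\sum_{j\neq i}z_j\phi(z_iz_j).
\end{equation}
By a {\sl solution} we mean a nonzero $z$ satisfying (\ref{sys}), with $z_iz_j<1$ for $i\neq j$. The configuration determines $z$ up to sign, and $z$ determines the configuration. We write $t_*$ for the common value of the $t_i$, and $P_k=\sum z_i^k$.

We use square brackets for divided differences. If $z_i\neq z_j$, the equation $t_i=t_j$ reads
\begin{equation}\label{pair}
\phi(z_iz_j)=\sum_{k\neq i,j}z_k^2\,\phi[z_iz_k,z_jz_k],
\end{equation}
where all the terms are nonnegative. Suppose that the least $z_i$ is $-L$, taken $p$ times, and the greatest is $c$, taken $r$ times. Set
$$\lambda=Lc,\qquad u_L=\frac{L^2+\lambda}{1+\lambda},\qquad u_c=\frac{c^2+\lambda}{1+\lambda}.$$
Writing (\ref{pair}) for these two values and dividing by $\phi(-\lambda)$, we get
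\begin{equation}\label{ext}
1=\frac{(p-1)L}{L+c}(\phi(u_L)-1)+\frac{(r-1)c}{L+c}(\phi(u_c)-1)
+\sum_{-L<z_k<c}\frac{z_k^2\,\phi[-Lz_k,cz_k]}{\phi(-\lambda)}.
\end{equation}
The first term is absent if $p=1$, and the second if $r=1$.

\medskip
{\sl Property 1.} All the derivatives of $\phi$ are positive for $u<1$, and $(1-u)\phi'=\frac23\phi$. The Taylor coefficients at $0$ satisfy $(m+1)\phi_{m+1}=(m+\frac23)\phi_m$, so $\phi_1=\frac23$, $\phi_2=\frac59$, $\phi_3=\frac{40}{81}$. For $0\leq u<1$ we have $\phi(u)-1\geq 4u/(6-5u)$.

{\sl Property 2.} For $u<1$,
$$\phi(u)=\int_0^1\frac{d\mu}{1-\tau u},\qquad d\mu=\frac{\sqrt3}{2\pi}\,\tau^{-1/3}(1-\tau)^{-2/3}d\tau .$$
In particular $\int\tau^md\mu=\phi_m$.

{\sl Property 3.} Let ${\cal L}F=(1-x^2)F'''-\frac{16}{3}xF''-4F'$. The function $E(x)=x\phi(x^2)$ satisfies $E'>0$ and ${\cal L}E=0$ for $|x|<1$. The function $x\mapsto y\phi(xy)$ has a negative image under ${\cal L}$ when $x^2\leq\frac7{10}$ and $0<y^2\leq\frac7{10}$.

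{\sl Proof.} The last inequality in Property 1 follows from $\phi_{m+1}\geq\frac56\phi_m$ for $m\geq1$. Property 2 is Euler's integral. The equation ${\cal L}E=0$ is the recursion for the $\phi_m$. Finally,
$${\cal L}\bigl(y\phi(xy)\bigr)=\frac8{27}\,y^2(1-xy)^{-11/3}\bigl((1-xy)^2-10(1-y^2)\bigr),$$
and $1.7^2<3$. $\Box$

\medskip
{\bf Lemma 1.} Consider a solution with all $z_i^2\leq\frac7{10}$, and set $t(x)=\sum_j z_j\phi(xz_j)-E(x)$, so that $t(z_i)=t_*$. The $z_i$ take at most three values. If they take three values $a<b<c$, then $t'(b)>0$ and $t_*$ has the sign of $b$.

{\sl Proof.} By Property 3, for $x^2\leq\frac7{10}$,
$$\Bigl((1-x^2)^{8/3}E'^2\,(t'/E')'\Bigr)'=(1-x^2)^{5/3}E'\,{\cal L}t<0 .$$
So $t'/E'$ is strictly monotone, or strictly increasing and then strictly decreasing. Hence $t'$ has at most two zeros. If it has two, it is positive between them and negative outside. By Rolle's theorem there are at most three values. If there are three, then $t'(b)>0$, $t<t_*$ between $a$ and $b$, and $t>t_*$ between $b$ and $c$. We conclude by noting that $a<0<c$ and $t(0)=0$. $\Box$

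\medskip
{\bf Lemma 2.} Let $Y$ change sign once on $[0,1]$, from negative to positive, and let $w$ be positive and nondecreasing on $(0,1]$. If $\int Yd\mu$ is nonnegative (resp.\ positive), so is $\int Yw\,d\mu$.

{\sl Proof.} This is Chebyshev's remark: $Yw\geq w(\tau_0)Y$, where $\tau_0$ is the point where the sign changes. $\Box$

\medskip
Given three bodies with distinct values $a,b,c$ of $z$, and a quantity $F$ attached to the bodies, we write $[F]$ for the second divided difference of its three values at the nodes $a,b,c$. We write $\sum'$ for a sum over the $n-3$ other bodies, and set $e=a+b+c$, so that $\sum'z_k=-e$. We also set
$$\Pi(s)=(1-as)(1-bs)(1-cs),\qquad D=(1-\tau ab)(1-\tau ac)(1-\tau bc),$$
and $t_i^\tau=\sum_{j\neq i}z_j/(1-\tau z_iz_j)$. By Property 2, $t_i=\int t_i^\tau d\mu$.

\medskip
{\bf Lemma 3.} We have
$$[t^\tau]=\sum{}'\frac{\tau^2z_k^3}{\Pi(\tau z_k)}+\frac{2\tau^2abc-\tau e}{D},\qquad
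[zt^\tau]=\sum{}'\frac{\tau z_k^2}{\Pi(\tau z_k)}-\frac1D .$$
For a solution, both expressions have zero integral with respect to $\mu$.

{\sl Proof.} If $R$ is a polynomial of degree at most 2, the second divided difference of $R(x)/(1-sx)$ at nodes $x_1,x_2,x_3$ is $s^2R(1/s)/\prod(1-sx_i)$. This gives the sums $\sum'$. In the remaining terms, the coefficient of $(1-\tau ab)^{-1}$ is respectively
$$\frac{c-a-b}{(c-a)(c-b)}\qquad\hbox{and}\qquad\frac{-ab}{(c-a)(c-b)}.$$
So these terms are the second divided differences of $(2abc-eu)/(1-\tau u)$ and $-u^2/(1-\tau u)$ at the nodes $u=ab,ac,bc$, and the same formula applies. The case $abc=0$ follows by continuity. $\Box$

\bigskip
\centerline{\bf 3. Symmetry result}
\medskip

We call a solution {\sl concave} if, after a possible change of sign, one $z_i$ is negative and all the others are positive.

\medskip
{\bf Proposition 1.} If a solution satisfies $z_1<0<z_2\leq\cdots\leq z_n$, then $z_2=z_{n-1}$.

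{\sl Proof.} Suppose that $b=z_2<c=z_{n-1}$, and let $a=z_1=-L$. As $n\geq5$, we have $L\geq2(b+c)$. In the first formula of Lemma 3 the sum $\sum'$ is positive, so $L-b-c-2\tau Lbc<0$ for some $\tau$. Hence $bc>1/4$. Let $m=(b+c)/2$ and $w=m^2$. Then $1/4<w<cz_n<1$.

Since $\phi'$ is convex, $\phi[by,cy]\geq\phi'(my)$. The function $y^2\phi'(my)$ increases with $|y|$ on each side of zero, and is convex for $y>0$. We write (\ref{pair}) for the bodies $2$ and $n-1$, keep only $k=1,3,n$, and use $z_1\leq-4m$, $z_3\geq b$, $z_n\geq c$. This gives
$$\phi(w)-2w\phi'(w)\geq16w\phi'(-4w).$$
The left side decreases with $w$, and is less than $0.68$ at $w=1/4$. The right side increases and then decreases, and it exceeds $0.72$ at both $w=1/4$ and $w=1$. This is a contradiction. $\Box$

\medskip
{\bf Proposition 2.} If a solution is not concave, then all $z_i^2<\frac7{10}$, and the $z_i$ take at most three values.

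{\sl Proof.} We order the $z_i$ increasingly, and choose the sign so that $L=-z_1\geq c=z_n$. Then $b=z_2\leq0$. Let $\rho=c/L\leq1$. By Lemma 1 it is enough to bound $L$.

{\sl First case:} $z_1=z_2$. By (\ref{ext}), $\phi(u_L)\leq2+\rho$, that is,
$$\frac{1+\rho L^2}{1-L^2}\leq(2+\rho)^{3/2}.$$
The right side is less than $(10+7\rho)/3$ at $\rho=0$ and at $\rho=1$, hence on $[0,1]$ by convexity. So $L^2<\frac7{10}$.

{\sl Second case:} $z_1<z_2$. We claim that $L^2<\frac12$. Apply Lemma 3 to the bodies $1,2,n$ and form $[t^\tau]-b[zt^\tau]$. The sum $\sum'$ is nonnegative, because $\tau z_k\geq b$. So
\begin{equation}\label{sec}
\int\frac{\tau(L-c)+|b|(2\lambda\tau^2+\tau-1)}{D}\,d\mu\leq0 .
\end{equation}
If $b=0$, the integrand is nonnegative, so $\sum'$ must vanish. Then $z_2=\cdots=z_{n-1}=0$, which contradicts (\ref{pair}) for the bodies 1 and $n$.

If $b<0$, we use $L-c\geq|b|(1-\rho)$. The integrand in (\ref{sec}) is at least $|b|Yw$, where
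$$Y=\frac{2\lambda\tau^2+(2-\rho)\tau-1}{1+\lambda\tau}=2\tau-\frac{1+\rho\tau}{1+L^2\rho\tau},\qquad
w=\frac1{(1-\tau L|b|)(1+\tau c|b|)}.$$
The function $Y$ changes sign once, and $w$ is increasing. If $L^2\geq\frac12$, then $Y>2\tau-\frac43$ for $\tau<1$, so $\int Yd\mu>0$. By Lemma 2 this contradicts (\ref{sec}). $\Box$

\medskip
Bodies with the same value of $z$ can be permuted without changing the mutual distances, so Propositions 1 and 2 establish the symmetry. We now determine which multiplicities occur. We say that $z$ is of {\sl type} $(p,q,r)$ if it takes three values $a=-L<b<c$, respectively $p$, $q$ and $r$ times.

For a non-concave solution with three values and $b>0$, we set $d=c-L$ and $\epsilon=Lbc$, so that $e=b+d$. Then
\begin{equation}\label{D}
D=(1+\tau\lambda)(1-\tau bd-\tau^2\lambda b^2),\qquad
\Pi(\tau z_k)=\frac{(1-\tau z_k^2)D}{1+\tau\epsilon/z_k}.
\end{equation}
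Lemma 3 becomes $[t^\tau]=\tau N/D$ and $[zt^\tau]=A/D$, with
\begin{equation}\label{NA}
N=\sum{}'\frac{\tau z_k^2(z_k+\tau\epsilon)}{1-\tau z_k^2}-e-2\tau\epsilon,\qquad
A=\sum{}'\frac{\tau z_k(z_k+\tau\epsilon)}{1-\tau z_k^2}-1 .
\end{equation}
Writing $\langle F\rangle=\int F\,d\mu/D$, we have $\langle\tau N\rangle=\langle A\rangle=0$.

\medskip
{\bf Proposition 3.} Consider a non-concave solution of type $(p,q,r)$. If $b=0$, then $p=r\geq2$ and $c=L$. If $b>0$, then $p>r\geq2$ and $c>L$.

{\sl Proof.} If $b=0$, then $t_*=0$ and $pL=rc$. The equations give $(p-1)\phi(u_L)=p$ and $(r-1)\phi(u_c)=r$, so $p,r\geq2$. Moreover $pu_L=ru_c$, and $pu_L=p\bigl(1-(1-1/p)^{3/2}\bigr)$ is a strictly increasing function of $p$. So $p=r$.

Let now $b>0$. Then $p\geq2$, since the solution is not concave, and $t_*>0$ by Lemma 1. Expanding $\sum(1-\frac23z_i^2)t_i$ in powers of the $z_i$, we find
\begin{equation}\label{pow}
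(n-\tfrac23P_2)\,t_*=\sum_{m\geq2}(\phi_m-\tfrac23\phi_{m-1})(P_mP_{m+1}-P_{2m+1}),
\end{equation}
where the coefficients $\phi_m-\frac23\phi_{m-1}$ are positive. Suppose that $c\leq L$. Write $\{m,m+1\}=\{k,l+1\}$ with $k$ and $l$ even, so that $k\leq2l$. As $P_1=0$,
$$P_{2m+1}-P_mP_{m+1}=\sum_{z_i>0}z_i\Bigl(P_k(L^l-z_i^l)-L^{k+l}+z_i^{k+l}\Bigr).$$
We have $P_k\geq2L^k+z_i^k$. With $y=z_i/L\leq1$, the large parenthesis is therefore at least $L^{k+l}(1-2y^l+y^k)\geq L^{k+l}(1-y^l)^2$. Then (\ref{pow}) gives $t_*\leq0$, which is false. So $c>L$, and $pL=qb+rc$ gives $p>r$.

It remains to exclude $r=1$. In that event the second case of Proposition 2, applied to $-z$, gives $c^2<\frac12$. Let $\delta=\epsilon+e/2$ and $f(y)=(y+\tau\epsilon)(\tau y-\delta)/(1-\tau y^2)$. By (\ref{NA}) and $\sum'z_k=-e$,
$$\tau N-\delta A=\tau(q-1)b\bigl(f(b)-f(a)\bigr)-\tau ef(a)+\delta-\tau e-2\tau^2\epsilon .$$
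We have $f(a)>0$. The difference $f(b)-f(a)$ has the sign of
$$\tau(1-\tau\epsilon\delta)(b-L)-(\delta-\tau^2\epsilon)(1-\tau Lb).$$
Here $\epsilon\delta<1$ and $\delta-\tau^2\epsilon\geq e/2$. Also $e(1-Lb)>2(b-L)$, because $e>2b-L$ and $eb<2c^2<1$. So $f(b)<f(a)$, and $\tau N-\delta A\leq\delta(1-2\tau^2)$. This implies $\langle\tau^2-\frac12\rangle\leq0$. But
$$\int\frac{\tau^2-1/2}{1+\tau/2}\,d\mu=\frac72\Bigl(\frac23\Bigr)^{2/3}-\frac83>0,$$
and $(1+\tau/2)/D$ is increasing by (\ref{D}), since $\lambda<\frac12$. This contradicts Lemma 2. $\Box$

\bigskip
\centerline{\bf 4. The symmetric configurations}
\medskip

By Section 3, up to sign, a solution takes two values, or is of type $(1,n-2,1)$ with $b>0$, or is of type $(p,q,r)$ with $p\geq r\geq2$ and $b\geq0$. We first check that counting solutions is the same as counting configurations.

\medskip
{\bf Lemma 4.} Every solution comes from a central configuration of dimension $n-2$.

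{\sl Proof.} Consider the form $Q(v)=-\sum_{i\neq j}\phi(z_iz_j)v_iv_j$ on the hyperplane $\sum v_i=0$. By (\ref{sys}), $z$ is in its kernel. It is enough to show that $Q$ is nonnegative of rank $n-2$. Indeed, by the classical criterion for Euclidean distances, the $\phi(z_iz_j)$ are then the squared distances of a configuration of dimension $n-2$ with $\sum z_i{\bf x}_i=0$. This configuration is central, because $1-s_{ij}^{-3/2}=z_iz_j$.

Group the bodies according to the value of $z$. The zero-sum vectors supported on one group form subspaces on which $Q$ is positive definite. These subspaces are $Q$-orthogonal to each other, and to the vectors which are constant on each group. This settles the case of two values. With three values, we need one vector, constant on each group, where $Q>0$. For the type $(1,n-2,1)$ we take $(1,0,\dots,0,-1)$.

For the other types, let $V_a,V_b,V_c$ be the sums of $v$ over the groups. On the plane $V_a+V_b+V_c=0$ we can write $Q=\nu_aV_a^2+\nu_bV_b^2+\nu_cV_c^2$, where
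$$\nu_b=\frac{\phi(b^2)}{q}+\phi(ab)+\phi(bc)-\phi(ac)-\phi(b^2).$$
This is positive, because $\partial_x\partial_y\phi(xy)>0$ for $|xy|<1$. As $z$ is in the kernel, $rc\,\nu_c=qb\,\nu_b\geq0$. So $Q>0$ at $V=(0,1,-1)$. $\Box$

\medskip
The equations $t_1=\cdots=t_n$ express that $z$ is a critical point, on the hyperplane $\sum z_i=0$, of
$${\cal F}(z)=-3\sum_{i<j}(1-z_iz_j)^{1/3},$$
since $\partial{\cal F}/\partial z_i=t_i$. The Hessian matrix ${\cal H}$ is given by
\begin{equation}\label{hess}
({\cal H}v)_i=\sum_{j\neq i}\Bigl(\phi(z_iz_j)v_j+z_j\phi'(z_iz_j)(z_iv_j+z_jv_i)\Bigr).
\end{equation}
Consider a ray $sz$, $s>0$, on which some product $z_iz_j$ with $i\neq j$ is positive. The derivative of ${\cal F}$ along the ray is $s\sum_{i\neq j}z_iz_j\phi(s^2z_iz_j)$. The sum has a positive derivative, and goes from $-P_2$ to $+\infty$. So ${\cal F}$ has exactly one critical point on the ray, and it is a nondegenerate minimum.

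\medskip
{\bf Proposition 4.} If $p+r=n$ with $p,r\geq1$, there is exactly one solution taking a negative value $a$ on $p$ given bodies and a positive value $c$ on the others. If $p,r\geq2$, then $t'(a)<0$ and $t'(c)<0$.

{\sl Proof.} These vectors form one ray, which gives the first statement. Let $p,r\geq2$ and $\xi=pu_L=ru_c$. If $\xi\geq\frac32$, Property 1 gives $(r-1)(\phi(u_c)-1)\geq6(r-1)/(6r-\frac{15}2)>1$, and likewise for $p$. This contradicts (\ref{ext}), so $\xi<\frac32$. Now
$$t'(c)=(r-2)c^2\phi'(c^2)+pL^2\phi'(-\lambda)-\phi(c^2).$$
Using $\phi(-\lambda)<\phi(c^2)$, we get
$$1+\frac{t'(c)}{\phi(c^2)}\leq\frac{2\xi}3\Bigl(\frac{c}{L+c}\cdot\frac{r-2}{r-\xi}+\frac{L}{L+c}\Bigr)<1.$$
The same argument applies to $a$. $\Box$

\medskip
Now fix a type $(p,q,r)$. Let ${\cal P}$ be the plane of zero-sum vectors which are constant on each of the three groups. We label its rays by $\rho=c/L$, and call $W(\rho)$ the minimum of ${\cal F}$ on the ray. The solutions of this type are the critical points of $W$ in the interval where $a<b<c$. We shall use two facts.

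First, $W'$ has the sign of $[t]$, computed at the minimum point. Indeed $[t]=\sum v_it_i$ for a vector $v\in{\cal P}$ which is positive on the first and third groups, and such a vector increases $\rho$. Second, at a solution we have $z\cdot{\cal H}z>0$. So $W''>0$ if ${\cal H}$ is positive definite on ${\cal P}$, and $W''<0$ if it takes a negative value on ${\cal P}$.

The next proposition concerns the class studied in [Lea] and [DiT]. We give a direct proof of what we need for equal masses.

\medskip
{\bf Proposition 5.} There is exactly one solution of type $(1,n-2,1)$ with $b>0$.

{\sl Proof.} Here $q=n-2\geq3$, $qb=(1-\rho)L$ and $1/(q+1)<\rho<1$. Lemma 3 gives
$$[t^\tau]=\frac{\tau b\,\bigl(q-1-2\lambda\tau+(q+1)\lambda b^2\tau^2\bigr)}{(1-\tau b^2)D}.$$
The trinomial has no real root if $\lambda<(q^2-1)b^2$, that is, if $\rho/(1-\rho)^2<1-q^{-2}$. So $W'>0$ for $\rho\leq\rho_0$, where $\rho_0=0.36$ if $q=3$ and $\rho_0=0.37$ if $q\geq4$. When $\rho\to1$ with $L$ fixed, ${\cal F}$ tends to a constant minus $3(1+L^2)^{1/3}$. As $L$ is arbitrary, $W\to-\infty$. Hence there is a solution, and every solution has $\rho>\rho_0$. For uniqueness it is enough to prove that $W''<0$ at every solution.

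The middle group is a regular simplex with squared circumradius $R=\frac{q-1}{2q}\phi(b^2)$. The two other bodies are on its axis, on the same side, at squared heights $X$ and $X/\rho^2$. With $\sigma=Lb$ we have $b^2=(1-\rho)\sigma/q$ and
\begin{equation}\label{pyt}
\phi(-\sigma)=R+X,\qquad\phi(\rho\sigma)=R+\frac X{\rho^2},\qquad\phi(-\lambda)=\frac{(1-\rho)^2X}{\rho^2}.
\end{equation}
Take $v=((2\rho-1)a,-b,\dots,-b,c)\in{\cal P}$. By (\ref{hess}),
$$v\cdot{\cal H}v=\sum_{i<j}\phi'(z_iz_j)(z_iv_j+z_jv_i)^2-Q(v),$$
and $Q(v)=Q(v+z)=8c^2\phi(-\lambda)$. We use the bounds $\lambda\phi'(-\lambda)<\frac23\phi(-\lambda)$ and $\sigma\phi'(-\sigma)\leq(2/5)^{5/3}<0.2172$. They give
\begin{equation}\label{test}
\frac{v\cdot{\cal H}v}{4(1-\rho)^2L^2}<0.2172(1-\rho)+Z-\Bigl(2-\frac{2\rho}3\Bigr)X,\qquad Z=\frac{2Rb^2}{3(1-b^2)} .
\end{equation}
To bound $\sigma$, we eliminate $X$ from (\ref{pyt}):
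\begin{equation}\label{sig}
\phi(-\sigma)=\rho^2\phi(\rho\sigma)+(1-\rho^2)\,\frac{q-1}{2q}\,\phi\Bigl(\frac{(1-\rho)\sigma}{q}\Bigr).
\end{equation}
The left side decreases with $\sigma$ and the right side increases. The right side also increases with $\rho\geq\rho_0$, because $\rho>(1-\rho)/q$ and $\rho^2>(q-1)/(2q^2)$.

{\sl First case:} $q=3$. At $\rho=0.36$, $\sigma=1.36$, the two sides of (\ref{sig}) are $0.5641\dots$ and $0.5675\dots$ So a solution has $\sigma<1.36$. This gives $R<0.419$, $Z<0.1142$ and $X>0.145$. With these bounds the right side of (\ref{test}) is negative at $\rho=0.36$, and decreases with $\rho$.

{\sl Second case:} $q\geq4$. At $\rho=0.37$, $\sigma=1.26$, the left side of (\ref{sig}) is $0.5806\dots$ The right side increases with $q$, and is $0.5831\dots$ for $q=4$. So a solution has $\sigma<1.26$ and $b^2<0.8/q$. Then
$$R+\tfrac34Z\leq\tfrac12(1-\tfrac54b^2)(1-\tfrac12b^2)(1-b^2)^{-5/3}\leq\tfrac12,$$
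because $(1-b^2)^{5/3}\geq1-\frac53b^2+\frac59b^4$. Hence $Z\leq(2-\frac23\rho)(\frac12-R)$. The right side of (\ref{test}) is thus at most $0.2172(1-\rho)-0.0806(2-\frac23\rho)$, which is negative for $\rho\geq0.37$. $\Box$

\medskip
{\bf Proposition 6.} If $p\geq r\geq2$ and $q\geq1$, there is exactly one solution of type $(p,q,r)$.

{\sl Proof.} At the two ends of the interval of $\rho$, the minimum point is one of the solutions of Proposition 4. At the end $b=c$, $[t]$ tends to $t'(c)/(c-a)<0$. At the end $b=a$, it tends to $-t'(a)/(c-a)>0$. So there is a solution.

If $p=r$, Proposition 3 applied to $z$ and to $-z$ shows that $b=0$. Then $\rho=1$, and the solution is unique. If $p>r$, the same proposition shows that $b>0$ and $c>L$. By Proposition 7 below, every critical point of $W$ in the interval is then a nondegenerate minimum, so there is only one. $\Box$

\medskip
{\sl Proof of the Theorem.} Proposition 4 gives the configuration (i), where one of the groups is a single body, and the configurations (iii) with $q=0$. Proposition 5 gives (ii), and Proposition 6 gives (iii) with $q>0$. The geometric descriptions follow from the orthogonal decomposition in Lemma 4. A configuration is convex exactly when at least two $z_i$ are positive and two are negative. All these configurations are distinct, since their vectors $z$ differ even up to sign and permutation. Finally, there are $\lfloor(n-2)^2/4\rfloor$ pairs $p\geq r\geq2$ with $p+r\leq n$. $\Box$

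\bigskip
\centerline{\bf 5. The second variation}
\medskip

In this section $z$ is a solution of type $(p,q,r)$ with $p>r\geq2$, so that $b>0$ and $d=c-L>0$. We keep the notation of (\ref{D}) and (\ref{NA}), and set
$$\omega=(b+L)(c-b)=\lambda+b(d-b).$$
Summing $(z_i-a)(z_i-c)$ and $(z_i-a)(z_i-b)$ over the bodies, we get
\begin{equation}\label{P2}
n\lambda=P_2+q\omega,\qquad nLb\leq P_2 .
\end{equation}

{\bf Lemma 5.} We have $\lambda<\frac25$, $c^2<\frac23$ and $P_2<2$.

{\sl Proof.} Let $M=6+\lambda$. By convexity $\phi[-Lb,cb]\geq\phi'(bd/2)>4/M$. So (\ref{ext}) and Property 1 give
$$\frac{4(p-1)L^2}{M-5L^2}+\frac{4(r-1)c^2}{M-5c^2}+\frac{4qb^2}{M}\leq1 .$$
We expand the first two terms in geometric series, and use $p\geq3$ and $2L^{2k}+c^{2k}\geq2\sqrt2\,\lambda^k$. We get $8\sqrt2\,\lambda\leq6-4\lambda$, so $\lambda<\frac25$.

As $pL>2c$, we have $(p-1)L^2\geq\lambda$. Hence $4\lambda/M+4c^2/(M-5c^2)\leq1$, which fails if $c^2\geq\frac23$. Finally, multiplying the displayed inequality by $M/4$, we get
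$$P_2\leq\frac M4+\Bigl(c^2-\frac{5c^4}{M-5c^2}\Bigr)+\Bigl(L^2-\frac{10L^4}{M}\Bigr)
\leq M\Bigl(\frac14+\frac{3-2\sqrt2}{5}+\frac1{40}\Bigr)<2.\quad\Box$$

We record some consequences. Let $I_k=\int\tau^k(1+\tau\lambda)^{-1}d\mu$. Then
\begin{equation}\label{mom}
\langle\tau\rangle\geq I_1>\tfrac12,\qquad \lambda I_2=\tfrac23-I_1<\tfrac16,\qquad I_1\geq\tfrac65I_2,\qquad
\lambda d^2\leq\tfrac4{27}c^4<\tfrac{16}{243}.
\end{equation}
The first follows from (\ref{D}) and $I_1\geq\frac52(1-\phi(-\frac25))$. The third holds because $\int\tau(1-\frac65\tau)d\mu=0$ and $(1+\tau\lambda)^{-1}$ is decreasing.

\medskip
{\bf Lemma 6.} Let $y_i^\tau=\sum_{j\neq i}z_j^2/(1-\tau z_iz_j)$. Then
\begin{equation}\label{id1}
D[y^\tau]=A-\tau P_2,\qquad D[zy^\tau]=N,\qquad D[z^2t^\tau]=N+n\epsilon\tau,
\end{equation}
\begin{equation}\label{id2}
t_*=\langle N\rangle+n\epsilon\langle\tau\rangle=\epsilon\bigl(P_2\langle\tau^2\rangle-\langle\tau A\rangle\bigr).
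\end{equation}
Moreover $\langle N\rangle=-b\langle K\rangle$, where
$$K=\frac{D+q\omega\tau(1+\tau^2\lambda b^2)}{1-\tau b^2}-\lambda P_2\tau^2 .$$

{\sl Proof.} As $P_1=0$, we have $\sum_jz_j/(1-sz_j)=s(P_2-n\epsilon s)/\Pi(s)$. Together with (\ref{D}), this gives, for each body,
\begin{equation}\label{ty}
t^\tau=z(\tau y^\tau-1),\qquad D(y^\tau-zt^\tau)=(P_2-n\epsilon\tau z)(1+\tau\epsilon/z).
\end{equation}
Taking divided differences and using $[1/z]=-1/\epsilon$, we get (\ref{id1}) and $[t^\tau/z]=\tau[y^\tau]$. Integrating this relation and the last one in (\ref{id1}) gives (\ref{id2}). Finally, we solve (\ref{ty}) for $t^\tau$ at $z=b$ and use (\ref{P2}). The result is $Dt^\tau=n\epsilon\tau-bK$, which we integrate and compare with (\ref{id2}). $\Box$

\medskip
{\bf Lemma 7.} We have $b<\frac35d$.

{\sl Proof.} As $\langle\tau N\rangle=0$, Lemma 6 gives $\langle K+(1-\tau)N/b\rangle=0$. We assume $d\leq\frac53b$ and show that this quantity is positive.

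For $q=1$ the fraction in $K$ is the polynomial $1+2\tau\lambda-\tau^2\lambda b(d-b)$. Setting $U=(q-1)\omega\tau/(1-\tau b^2)$, we therefore have
$$K\geq1+2\tau\lambda-\tau^2\lambda(2+d^2/4)+U .$$
Next, using $\sum'z_k=-e$,
$$(1-\tau L^2)\sum{}'\frac{z_k^3}{1-\tau z_k^2}=\sum{}'\frac{z_k(z_k^2-L^2)}{1-\tau z_k^2}-eL^2 .$$
Here $c(c^2-L^2)\geq2\lambda d$, $L^2-b^2\leq\omega$ and $L^2\leq\lambda<\frac25$. Since $r\geq2$, (\ref{NA}) gives
$$N\geq-b-d-2\tau\lambda b+\frac{\tau\lambda(d-b)}{1-\tau L^2}-\frac53\,bU .$$
The coefficient of $d$ in this expression is negative, so we may replace $d$ by $\frac53b$. This gives $N/b\geq-\frac83-\frac43\tau\lambda-\frac53U$. Therefore
$$K+(1-\tau)N/b\geq Y+\frac{5\tau-2}{3}\,U,\qquad
Y=\frac{8\tau-5}3+\frac23\tau\lambda-\tau^2\lambda\Bigl(\frac23+\frac{d^2}4\Bigr).$$
As $U/D$ is nondecreasing, $\langle(5\tau-2)U\rangle\geq0$ by Lemma 2. The function $Y$ is increasing, and by (\ref{mom}) and $I_2\leq\frac59$,
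$$\int\frac{Y\,d\mu}{1+\tau\lambda}=\frac19+\frac73\lambda I_1-\Bigl(\frac{10}3+\frac{d^2}4\Bigr)\lambda I_2
\geq\frac19-\frac4{45}-\frac{20}{2187}>0 .$$
So $\langle Y\rangle>0$ by Lemma 2 and (\ref{D}). $\Box$

\medskip
It follows that
\begin{equation}\label{bc}
\omega\geq\lambda,\qquad c-b\geq L,\qquad bc\leq\tfrac35(\tfrac23-\lambda).
\end{equation}
In particular $bc<\frac12$, so each term of the sum defining $A$ in (\ref{NA}) increases with $\tau$. As $\langle A\rangle=0$, this gives $\langle\tau A\rangle\geq0$.

By (\ref{hess}), $({\cal H}z)_i=t_*+2G_i$, where $G_i=z_i\sum_{j\neq i}z_j^2\phi'(z_iz_j)$.

\medskip
{\bf Lemma 8.} We have $[zG]>0$, and the ratio $\delta=[G]/[zG]$ satisfies $\frac43b\leq\delta<1/c$.

{\sl Proof.} As $G_i$ has the sign of $z_i$, we have $[zG]-c[G]=G[a,b]>0$. Since $\frac43bc<1$, it is enough to prove that $[G]\geq\frac43b[zG]$.

We expand
$$\frac1{\Pi(\tau)}=\sum h_m\tau^m,\qquad\frac1D=\sum g_m\tau^m,\qquad\frac ND=\sum N_m\tau^m,\qquad\frac AD=\sum A_m\tau^m,$$
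and set $S_k=\sum'z_j^k$. By (\ref{D}) and (\ref{NA}), $N/D=\sum'z_k/\Pi(\tau z_k)-(n-1)\epsilon\tau/D$. So $A_0=-1$ and, for $m\geq1$,
$$N_m=S_{m+1}h_m-(n-1)\epsilon g_{m-1},\qquad A_m=S_{m+1}h_{m-1}-g_m .$$
We have $[G]=\sum(m+1)\phi_{m+1}N_m$ and $[zG]=\sum m\phi_mA_m$, while
$$\sum\phi_{m+1}N_m=\sum\phi_mA_m=0,\qquad\sum\phi_mN_m=-b\langle K\rangle .$$
Using the identity $(m-5)\phi_{m+1}+\frac{10}3\phi_m=\frac{m(m-1)}{m+1}\phi_m$, we obtain
\begin{equation}\label{main}
[G]-\tfrac43b[zG]=\tfrac{10}3b\langle K\rangle-\tfrac43b
+\sum_{m\geq2}(m-1)\phi_m\Bigl(S_{m+1}\theta_m-\tfrac{m}{m+1}(n-1)\epsilon g_{m-1}+\tfrac43bg_m\Bigr),
\end{equation}
where $\theta_m=\frac m{m+1}h_m-\frac43bh_{m-1}$. We bound the three parts of the sum in turn, noting that $\frac m{m+1}\phi_m\leq\frac{10}{27}$.

{\sl First part.} We claim that $\theta_m\geq0$. We have
$$\frac1{\Pi(s)}=\sum_{k\geq0}\frac{\lambda^ks^{2k}}{(1-bs)(1-ds)^{k+1}}.$$
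By the Hermite--Genocchi formula, the coefficient of $s^j$ in $(1-bs)^{-1}(1-ds)^{-k-1}$ is $\binom{j+k+1}{k+1}$ times the $j$-th moment of a probability measure on $[b,d]$. The mean of this measure is $(b+(k+1)d)/(k+2)\geq\frac43b$, by Lemma 7. So for $1\leq j\leq m$ this coefficient is at least $\frac{m+1}m\cdot\frac43b$ times the previous one. Summing over $k$, with $j=m-2k$, proves the claim.

For odd $m$, $S_{m+1}\geq0$. For even $m$,
$$S_{m+1}=\sum{}'z_k(z_k^m-L^m)-eL^m\geq-qbL^m,$$
because $c(c^m-L^m)\geq dL^m$. The coefficient of $s^j$ in $(1+Ls)^{-1}(1-cs)^{-1}$ lies in $[0,c^j]$, so $h_m\leq c^{m+1}/(c-b)\leq c^{m+1}/L$. The first part is thus at least
$$-\frac{10}{27}\,qbc^2\sum_{m\ {\rm even}}(m-1)\lambda^{m-1}
\geq-\frac{20}{81}\,qb\lambda\,\frac{1+\lambda^2}{(1-\lambda^2)^2}\geq-\frac5{12}\,qb\omega .$$

{\sl Second part.} The coefficient of $\tau^j$ in $(1+\tau Lb)^{-1}(1-\tau bc)^{-1}$ lies in $[0,(bc)^j]$. So $g_k\leq\bar g_k$, where $\sum\bar g_k\tau^k=(1-\tau bc)^{-1}(1-\tau^2\lambda^2)^{-1}$. By (\ref{bc}),
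$$\sum k\bar g_k=\frac1{(1-bc)(1-\lambda^2)}\Bigl(\frac{bc}{1-bc}+\frac{2\lambda^2}{1-\lambda^2}\Bigr)
\leq\frac53\Bigl(\frac23-\lambda+\lambda\Bigr)=\frac{10}9 .$$
As $n\epsilon\leq b(2+q\omega)$, the second part is at least $-\frac5{12}b(2+q\omega)$.

{\sl Third part.} It is $\frac43b\int\bigl(1-1/D+\tau(1/D)'\bigr)d\mu$. This is nonnegative, because $1/D$ is convex in $\tau$, being a product of log-convex functions.

Finally, $\langle K\rangle\geq1+q\omega\langle\tau\rangle-2\lambda\langle\tau^2\rangle$. With $\langle\tau\rangle>\frac12$, $q\omega\geq\lambda$ and $2\tau^2-\tau\leq\tau^3$, we see that (\ref{main}) is at least
$$b\Bigl(\frac76-\frac56\lambda-\frac{10}3\lambda\langle\tau^3\rangle\Bigr).$$
By (\ref{bc}), $D\geq(1+\tau\lambda)(1-\tau bc)\geq\min\bigl(1,\frac35(1+\lambda)^2\bigr)$, so $\lambda/D\leq\frac25$. The last parenthesis is therefore at least $\frac76-\frac13-\frac43\cdot\frac{40}{81}>0$. $\Box$

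\medskip
{\bf Proposition 7.} The Hessian ${\cal H}$ is positive definite on ${\cal P}$.

{\sl Proof.} Let $u\in{\cal P}$ be the vector such that $u\cdot F=[F]-\delta[zF]$ for every $F$ which is constant on each group. Then $u\cdot{\cal H}z=0$, so we need only prove $u\cdot{\cal H}u>0$. By Lemma 8, $u$ is positive on the first and third groups, and negative on the middle one.

Let $v_i^0=1-z_i^2$, and let $v^1$ be equal to $1/q$ on the middle group and to zero elsewhere. The vector $v=v^0-(n-P_2)v^1$ is in ${\cal P}$, and it is also positive on the first and third groups. As $a<0<c$, it is the sum of a positive multiple of $u$ and a multiple of $z$. So it is enough to prove $u\cdot{\cal H}v>0$.

We first compute $f={\cal H}v^0$. Since $z_iv_j^0+z_jv_i^0=(z_i+z_j)(1-z_iz_j)$, Property 1 removes the derivative from (\ref{hess}):
$$f_i=\sum_{j\neq i}\phi(z_iz_j)\bigl(1+\tfrac23z_iz_j-\tfrac13z_j^2\bigr)
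=n-1+\tfrac23z_it_*+\int\bigl(\tau z_it_i^\tau-\tfrac13y_i^\tau\bigr)d\mu .$$
By Lemma 6 and $\langle\tau A\rangle\geq0$,
$$[f]=\langle\tau A\rangle+\tfrac13P_2\langle\tau\rangle\geq\tfrac13P_2\langle\tau\rangle,$$
$$[zf]=n\epsilon\langle\tau^2\rangle+\tfrac13n\epsilon\langle\tau\rangle+\tfrac13t_*\leq\tfrac13\epsilon(4n+P_2)\langle\tau\rangle .$$
Next, ${\cal H}v^1=\chi+t'(b)v^1$, where $\chi_i=\sum(m+1)\phi_m(bz_i)^m$. The $h_m$ are nonnegative, and $(m+2)\phi_{m+1}\leq\frac54(m+1)\phi_m$ for $m\geq1$. So
$$[z\chi]=\sum_{m\geq1}(m+1)\phi_mb^mh_{m-1}\geq2b\int\frac{\tau\,d\mu}{\Pi(\tau b)}\geq2b\langle\tau\rangle,
\qquad[\chi]\leq\tfrac54b[z\chi].$$
By Lemma 1, $t'(b)>0$, while $u\cdot v^1<0$. Hence
$$u\cdot{\cal H}v\geq[f]-\delta[zf]+(n-P_2)(\delta-\tfrac54b)[z\chi].$$
By (\ref{P2}), $P_2\leq n\lambda$, and we get
$$\frac{3\,u\cdot{\cal H}v}{\langle\tau\rangle}\geq P_2-\delta\epsilon(4n+P_2)+6nb(1-\lambda)\Bigl(\delta-\frac54b\Bigr).$$
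The right side increases with $\delta$, because $6(1-\lambda)>\lambda(4+\lambda)$. At $\delta=\frac43b$ it is equal to
$$P_2\Bigl(1-\frac43\lambda b^2\Bigr)-n\epsilon b\Bigl(\frac{35}6-\frac1{2\lambda}\Bigr).$$
By Lemma 7 and (\ref{mom}), $\frac43\lambda b^2<0.032$. By (\ref{P2}) and (\ref{bc}), $n\epsilon b\leq bcP_2\leq\frac35(\frac23-\lambda)P_2$. It remains to observe that
$$\frac35\Bigl(\frac23-\lambda\Bigr)\Bigl(\frac{35}6-\frac1{2\lambda}\Bigr)
=\frac35\Bigl(\frac{79}{18}-\frac{35\lambda}6-\frac1{3\lambda}\Bigr)
\leq\frac35\Bigl(\frac{79}{18}-2\sqrt{\frac{35}{18}}\,\Bigr)<0.961.\quad\Box$$

\bigskip
\centerline{\bf References}
\medskip

[ACS] A. Albouy, H.E. Cabral, A.A. Santos, {\sl Some problems on the classical $n$-body problem}, Celestial Mechanics and Dynamical Astronomy 113 (2012) pp.\ 369--375

[AFS] A. Albouy, Y. Fu, S. Sun, {\sl Symmetry of planar four-body convex central configurations}, Proc.\ R.\ Soc.\ A 464 (2008) pp.\ 1355--1365

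[Alb1] A. Albouy, {\sl Sym\'etrie des configurations centrales de quatre corps}, C.\ R.\ Acad.\ Sci.\ Paris 320 (1995) pp.\ 217--220

[Alb2] A. Albouy, {\sl The symmetric central configurations of four equal masses}, Contemporary Mathematics 198 (1996) pp.\ 131--135

[Alb3] A. Albouy, {\sl On a paper of Moeckel on central configurations}, Regular and Chaotic Dynamics 8 (2003) pp.\ 133--142

[AlF] A. Albouy, Y. Fu, {\sl Relative equilibria of four identical satellites}, Proc.\ R.\ Soc.\ A 465 (2009) pp.\ 2633--2645

[DiT] T. Dias, Y.-L. Tsai, {\sl Generalized Laura-Andoyer equations and the enumeration of some symmetrical classes of Dziobek configurations}, arXiv:2606.31582 (2026)

[Dzi] O. Dziobek, {\sl \"Uber einen merkw\"urdigen Fall des Vielk\"orperproblems}, Astronomische Nachrichten 152 (1900) pp.\ 33--46

[FaK] J.-C. Faug\`ere, I. Kotsireas, {\sl Symmetry theorems for the Newtonian 4- and 5-body problems with equal masses}, in Computer Algebra in Scientific Computing CASC'99, Springer (1999) pp.\ 81--92

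[HaM] M. Hampton, R. Moeckel, {\sl Finiteness of relative equilibria of the four-body problem}, Inventiones Mathematicae 163 (2006) pp.\ 289--312

[KoL] I. Kotsireas, D. Lazard, {\sl Central configurations of the 5-body problem with equal masses in three-dimensional space}, Journal of Mathematical Sciences 108 (2002) pp.\ 1119--1138

[Lea] E.S.G. Leandro, {\sl Finiteness and bifurcations of some symmetrical classes of central configurations}, Archive for Rational Mechanics and Analysis 167 (2003) pp.\ 147--177

[LiL] K. Liu, Y. Liu, {\sl Finiteness of Dziobek central configurations in the Newtonian five-body problem}, arXiv:2610.32751 (2026)

[Moe] R. Moeckel, {\sl Generic finiteness for Dziobek configurations}, Trans.\ Amer.\ Math.\ Soc.\ 353 (2001) pp.\ 4673--4686

[Mou] F.R. Moulton, {\sl The straight line solutions of the problem of $n$ bodies}, Annals of Mathematics 12 (1910) pp.\ 1--17

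[MZ1] M. Moczurad, P. Zgliczy\'nski, {\sl Central configurations in planar $n$-body problem with equal masses for $n=5,6,7$}, Celestial Mechanics and Dynamical Astronomy 131 (2019) article 46

[MZ2] M. Moczurad, P. Zgliczy\'nski, {\sl Central configurations in the spatial $n$-body problem for $n=5,6$ with equal masses}, Celestial Mechanics and Dynamical Astronomy 132 (2020) article 56

\end{document}
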